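\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=1in]{geometry}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\l{\lambda}
\def\ep{\varepsilon}
\def\SL{{\rm SL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\newcommand{\mat}[4]{\begin{pmatrix}#1 & #2 \\ #3 & #4\end{pmatrix}}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\newtheorem*{examples}{Examples}
\numberwithin{equation}{section}
\numberwithin{lemma}{section}

\title{Small analytic potentials and Liouville frequency vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a Diophantine frequency vector, Eliasson proved that analytic $\SL(2,\R)$ cocycles near a constant are almost reducible and that small analytic potentials have purely absolutely continuous spectrum. With one frequency this is known to need no arithmetic condition. We show that with two or more frequencies both statements fail for every exponentially Liouville vector. We also show that for a Baire generic vector, every trigonometric polynomial that is not a function of a single angle has purely singular continuous spectrum, however small it is. The proofs use a pair of independent small values of a linear form and the band structure of periodic operators.
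\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The discrete Laplacian on $\ell^2(\Z)$ has purely absolutely continuous spectrum, and this remains true after a periodic potential is added. The next case to consider is the quasi-periodic operator
\begin{equation}\label{H}
(H_{V,\a,x}u)_n=u_{n+1}+u_{n-1}+V(x+n\a)u_n,
\end{equation}
where $V$ is a real analytic function on $\T^d=\R^d/\Z^d$ and $\a,x\in\T^d$. If $\a$ is Diophantine and $V$ is small then some absolutely continuous spectrum survives, by the work of Dinaburg and Sinai \cite{DS}, and there is no other spectrum, by that of Eliasson \cite{El}.

This leads to the problem of deciding whether an arithmetic condition on $\a$ is really needed, and how strong it must be. For $d=1$ none is needed. This was shown for the first theorem by Avila, Fayad and Krikorian \cite{AFK} and for the second by Avila \cite{Av1}; see also \cite{HY} and \cite{YZ}.

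Much less is known for $d\geq2$. Bourgain \cite{Bo1} showed that the smallness required in Eliasson's theorem cannot be independent of $\a$. Hou, Wang and Zhou \cite{HWZ} proved that some absolutely continuous spectrum survives for a class of Liouville vectors, among them vectors with exponentially small divisors. They also report a counterexample of Avila and Jitomirskaya, in which $\a$ is a special super-Liouville vector and a typical analytic potential has no absolutely continuous spectrum.

We will prove that for $d\geq 2$ Eliasson's theorem fails for \emph{every} vector with exponentially small divisors. No other information about $\a$ is used. We also determine which analytic potentials obey the theorem of Dinaburg and Sinai for all frequencies: they are exactly the functions of a single angle.

Section \ref{coc} contains definitions and the known results that we use. Our theorems are stated in \S\ref{res}, and the later sections are devoted to their proofs.

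\section{Cocycles and spectra}\label{coc}

Call $\a\in\T^d$ {\it irrational} if $1,\a_1,\dots,\a_d$ are linearly independent over $\Q$. Write $|k|=|k_1|+\cdots+|k_d|$ for $k\in\Z^d$ and let $\|t\|_\T$ be the distance from $t$ to $\Z$. An irrational $\a$ is {\it Diophantine} if there are $c,\tau>0$ with $\|k\cdot\a\|_\T\geq c|k|^{-\tau}$ for all $k\neq0$. It is {\it exponentially Liouville} if
\[
\b(\a)=\limsup_{|k|\to\infty}\frac{-\log\|k\cdot\a\|_\T}{|k|}
\]
is positive or infinite. For a real analytic function or matrix $F$ on $\T^d$, let $\|F\|_h$ be the supremum of the norm of its holomorphic extension to the strip $\max_i|\im x_i|<h$.

A {\it cocycle} over $\a$ is a continuous map $A:\T^d\to\SL(2,\R)$. Its iterates and its Lyapunov exponent are
\[
A_n(x)=A(x+(n-1)\a)\cdots A(x),\qquad L(\a,A)=\lim_{n\to\infty}\frac1n\int_{\T^d}\log\|A_n(x)\|\,dx.
\]
It is {\it uniformly hyperbolic} if $\|A_n(x)\|\geq c\rho^n$ for all $x$ and $n\geq1$, with $c>0$ and $\rho>1$. This is an open condition, and such a cocycle has invariant stable and unstable line fields that depend continuously on $x$ and $A$ (see \cite{DF}). A cocycle with $L(\a,A)>0$ that is not uniformly hyperbolic is {\it nonuniformly hyperbolic}. These notions are unchanged when $A$ is replaced by a conjugate $B(x+\a)A(x)B(x)^{-1}$.

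A cocycle is {\it almost reducible} if a sequence of its conjugates tends to a constant. Several topologies are used for this in the literature, but a nonuniformly hyperbolic cocycle is not almost reducible even in the uniform one. Indeed, a limit with $|\tr|>2$ forces uniform hyperbolicity, while a limit with $|\tr|\leq2$ forces $L=0$ since $L$ is upper semicontinuous.

\begin{theorem*}[Eliasson]
Let $\a$ be Diophantine and $h>0$. Every cocycle close enough to a given constant in the norm $\|\cdot\|_h$ is almost reducible. If $\|V\|_h$ is small enough then $H_{V,\a,x}$ has purely absolutely continuous spectrum.
\end{theorem*}

The paper \cite{El} deals with continuous time. For the discrete statements see \cite{HA} and \cite{Ca}.

The operator (\ref{H}) is related to the cocycles
\[
S_{E-V}(x)=\mat{E-V(x)}{-1}{1}{0},\qquad E\in\R.
\]
Write $L(E)=L(\a,S_{E-V})$ and $Z(V,\a)=\{E\in\R;\ L(E)=0\}$. We need four facts, in which $\a$ is irrational and $V$ is analytic.
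\begin{enumerate}[label=(\Alph*)]
\item The spectrum of $H_{V,\a,x}$ is the set of $E$ for which $S_{E-V}$ is not uniformly hyperbolic (Johnson \cite{Jo}; see \cite{DF}).
\item For every $x$ the absolutely continuous spectrum is the essential closure of $Z(V,\a)$ (Ishii, Pastur, Kotani, Last and Simon; see \cite{LS} and \cite{DF}).
\item The function $L(E)$ is continuous (Bourgain \cite{Bo2}).
\item If $\max_i\|q\a_i\|_\T<q^{-q}$ for infinitely many $q\in\Z^+$ then $H_{V,\a,x}$ has no eigenvalues (Gordon \cite{Go}; see \cite{DF}).
\end{enumerate}

\begin{examples}\hfill
\begin{enumerate}[label=(\roman*)]
\item If $q_n$ are the denominators of the convergents of $\a_1$ then $\b(\a)\geq\limsup q_n^{-1}\log q_{n+1}$. So one coordinate is enough to make $\a$ exponentially Liouville.
\item Let $\xi$ be an exponentially Liouville number. For almost every $\theta$ the vector $(\theta,\theta+\xi)$ is exponentially Liouville although both of its coordinates are Diophantine.
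\item The {\it weak Liouvillean} vectors of \cite{HWZ} are those for which $\log q_{n+1}$ is bounded by a power of $q_n$ and the Diophantine inequality holds whenever $(k_2,\dots,k_d)\neq0$. The second condition holds for almost every $(\a_2,\dots,\a_d)$, whatever $\a_1$ may be. By (i), this class contains vectors with $\b(\a)=\infty$.
\end{enumerate}
\end{examples}

\section{Several frequencies}\label{res}

From now on $d\geq2$. Our first result produces nonuniform hyperbolicity near every constant that is not hyperbolic.

\begin{theorem}\label{t1}
Suppose that $\a\in\T^d$ is irrational and that
\begin{equation}\label{hyp}
0<2\pi h<(1-\tfrac1d)\b(\a).
\end{equation}
Then every $A_0\in\SL(2,\R)$ with $|\tr A_0|\leq2$ is a limit, in the norm $\|\cdot\|_h$, of nonuniformly hyperbolic cocycles over $\a$. In particular it is a limit of cocycles that are not almost reducible.
\end{theorem}

The same thing happens for Schr\"odinger operators, in any prescribed range of energies.

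\begin{theorem}\label{t2}
Let $\a$ and $h$ be as in Theorem \ref{t1}, let $\ep>0$ and let $I\subset(-2,2)$ be an open interval. There is a $V$ with $\|V\|_h<\ep$ and an open interval $J\subset I$ that meets the spectrum of $H_{V,\a,x}$ and on which $L(E)>0$. Hence $H_{V,\a,x}$ has singular spectrum for every $x$.
\end{theorem}

In view of example (iii), the spectrum in the theorem of Hou, Wang and Zhou need not be purely absolutely continuous.

Cai \cite{Ca} proved that if $\a$ is Diophantine and $V$ is small in $C^r$, for a suitable $r$ depending on $\a$, then the spectrum is purely absolutely continuous for every $x$. Our construction supplies the converse.

\begin{corollary}\label{c1}
An irrational $\a\in\T^d$ is Diophantine if and only if $H_{V,\a,x}$ has purely absolutely continuous spectrum for all $x$ and all $V$ in some neighborhood of $0$ in $C^\infty(\T^d)$.
\end{corollary}

In these results the potential depends on $\a$. We next ask what happens to a potential that is given in advance. Define the {\it rank} of $V$ to be the dimension of the span of $\{k;\ \widehat V(k)\neq0\}$. Thus $V$ has rank at most one exactly when $V(x)=W(k\cdot x)$ for some $k\in\Z^d$ and some function $W$ on $\T$.

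\begin{theorem}\label{t3}
There is a dense $G_\delta$ set of irrational $\a\in\T^d$ with the following property. For every real trigonometric polynomial $V$ of rank at least two, $L(E)>0$ for almost every $E$, and $H_{V,\a,x}$ has purely singular continuous spectrum for every $x$.
\end{theorem}

This applies, for instance, to $\l(\cos2\pi x_1+\cos2\pi x_2)$ for all $\l\neq0$ at once. For a general analytic potential we have to omit a few couplings.

\begin{theorem}\label{t4}
Let $V$ be real analytic of rank at least two. For each $\l\in\R$ outside a countable set, the conclusion of Theorem \ref{t3} holds for $\l V$ and a dense $G_\delta$ set of irrational $\a$.
\end{theorem}

The theorem of \cite{AFK} says that a small enough analytic potential on $\T$ has some absolutely continuous spectrum for every irrational frequency. Together with Theorem \ref{t4} it gives a characterization.

\begin{corollary}\label{c2}
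A real analytic $V$ has rank at most one if and only if there is a $\l_0>0$ such that $H_{\l V,\a,x}$ has some absolutely continuous spectrum whenever $|\l|<\l_0$ and $\a$ is irrational.
\end{corollary}

\begin{remarks}\hfill
\begin{enumerate}[label=(\roman*)]
\item Almost reducibility near constants has been proved under conditions of Brjuno--R\"ussmann type \cite{CC}, which allow divisors as small as $\exp(-|k|^{1-\delta})$. We do not decide what happens for the remaining vectors with $\b(\a)=0$, and we do not claim that the constant in (\ref{hyp}) is best possible.
\item The possibility of losing all absolutely continuous spectrum is due to Avila and Jitomirskaya, whose argument we have not seen. The point of Theorems \ref{t3} and \ref{t4} is that they apply to each potential of rank at least two. Slow deformations of periodic operators were used for related purposes by Avila \cite{Av3}.
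\item You and Zhou \cite{YZ} realized cocycles near a constant as return maps of flows near a constant. In our proof of Theorem \ref{t1} the return map is far from constant. That a slow angle can produce an almost Mathieu cocycle with large coupling is familiar from the adiabatic analysis of Fedotov and Klopp \cite{FK}.
\end{enumerate}
\end{remarks}

The arithmetic part of Theorem \ref{t1} is in \S\ref{two} and the analytic part is in \S\ref{flow}. They are combined in \S\ref{near}, where Theorem \ref{t2} and Corollary \ref{c1} are also proved. Periodic operators are studied in \S\ref{per} and applied to Theorems \ref{t3} and \ref{t4} in \S\ref{abs}.

\section{Two small divisors}\label{two}

When $d\geq2$, one very small value of the linear form $k\cdot\a+p$ is soon followed by an independent one.

\begin{lemma}\label{pair}
Let $(k,p)\in\Z^{d+1}$ be primitive with $k\neq0$. Suppose that $\eta=k\cdot\a+p$ satisfies $0<\eta\leq|k|^{-d}$ and $(d+1)\eta^{1-1/d}<1$. Then there is a $k'\in\Z^d$, linearly independent of $k$, and a $\g\in(-1,1)$ such that
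\[
|k'|\leq d\eta^{-1/d}\qquad\text{and}\qquad k'\cdot\a\equiv\g\eta\pmod 1.
\]
\end{lemma}
\begin{proof}
By Minkowski's theorem on linear forms there is a non-zero $(k',p')\in\Z^{d+1}$ with $\max_i|k_i'|\leq\eta^{-1/d}$ and $|k'\cdot\a+p'|<\eta$. Define $\g$ by $k'\cdot\a+p'=\g\eta$. Since $\eta\leq1$ we have $k'\neq0$. Since $(k,p)$ is primitive and $|\g|<1$, the vectors $(k,p)$ and $(k',p')$ are linearly independent.

Suppose that $k$ and $k'$ are dependent. Then $|k'|k\pm|k|k'=0$ for one choice of sign, so the integer
\[
|k'|p\pm|k|p'=|k'|\eta\pm|k|\g\eta
\]
is not zero. But its absolute value is at most $(d+1)\eta^{1-1/d}<1$.
\end{proof}

What matters is that $\eta|k'|$ is bounded by a positive power of $\eta$. For $d=1$ the next small value occurs only when $\eta|k'|$ is about $1$.

\section{A slow flow}\label{flow}

We begin with a stable form of Herman's bound \cite{He} for the almost Mathieu cocycle. The use of complex phases and convexity follows \cite{SS} and \cite{Av2}.

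\begin{lemma}\label{amo}
Let $\g,\theta\in\R$. For $-11\leq a\leq11$ let $G^a:\C/\Z\to\SL(2,\C)$ be holomorphic, real on $\R/\Z$ and continuous in $(a,y)$. Suppose that for $|\im y|\leq2$ every entry of
\[
G^a(y)-\mat{a+4\cos2\pi(y+\theta)}{-1}{1}{0}
\]
has absolute value at most $1$. Then for some $a$ the cocycle $G^a$ over $\g$ is nonuniformly hyperbolic.
\end{lemma}
\begin{proof}
Let $\mathcal C$ be the cone $|v_2|\leq|v_1|$ in $\C^2$. In the strip, the entries of $G=G^a(y)$ other than $G_{11}$ are at most $2$ in absolute value. So if $|G_{11}|\geq6$ and $v\in\mathcal C$ then
\begin{equation}\label{cone}
|(Gv)_1|\geq(|G_{11}|-2)|v_1|\geq4|v_1|\geq|(Gv)_2|.
\end{equation}

Fix $a$ and let $\ell(\tau)$ be the Lyapunov exponent of $y\mapsto G^a(y+i\tau)$. It is convex in $\tau$, being a limit of horizontal means of periodic subharmonic functions. For $\im y=1$ we have $|G_{11}|-2\geq2e^{2\pi}-15\geq1.9e^{2\pi}$, so (\ref{cone}) gives $\ell(1)\geq\log(1.9e^{2\pi})$. For $\im y=2$ we have $\|G\|\leq2e^{4\pi}+19\leq2.1e^{4\pi}$. Therefore
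\[
\ell(0)\geq2\ell(1)-\ell(2)\geq\log(1.9^2/2.1)>0.
\]

It remains to show that the $G^a$ cannot all be uniformly hyperbolic. If they were, then on the simply connected set $[-11,11]\times\R$ we could choose a continuous unit vector $u(a,y)$ spanning the unstable line. We would have
\[
G^a(y)u(a,y)=\kappa(a,y)u(a,y+\g)
\]
with $\kappa$ continuous and nowhere zero. Take $a=\pm11$. For real $y$ we have $\pm G_{11}\geq6$, so $\mathcal C$ is invariant. The unstable lines then lie in $\mathcal C$, because they attract all lines that are bounded away from the stable ones. Hence $u_1(a,y)$ has constant sign as a function of $y$, and $\kappa(a,y)$ has the sign of $G_{11}$. Thus $\kappa$ is positive for $a=11$ and negative for $a=-11$, a contradiction.
\end{proof}

We now obtain such a cocycle from a flow in which the dependence on $y$ is exponentially weak. For $M\geq1$ and $|a|\leq11$ set
\[
g(s)=M\sin2\pi s,\qquad f(y)=a-2+4\cos2\pi y,\qquad c=\Big(\int_0^1e^{2g(s)}ds\Big)^{-1}.
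\]
Since $\sin2\pi s\geq\frac12$ on an interval of length $\frac13$, we have
\begin{equation}\label{c}
c\leq3e^{-M}.
\end{equation}
For $|\g|\leq1$ define $\Phi^t(s,y)$ by $\Phi^0=I$ and
\begin{equation}\label{X}
\frac{\partial}{\partial t}\Phi^t(s,y)=X(s+t,y+\g t)\Phi^t(s,y),\qquad X(s,y)=\mat{g'(s)}{cf(y)}{c}{-g'(s)}.
\end{equation}
This matrix has determinant one, is entire and $\Z^2$-periodic in $(s,y)$, and is real when $s$ and $y$ are. Put
\begin{equation}\label{G}
G^a(y)=P\,\Phi^1(0,y)P^{-1},\qquad P=\mat1101.
\end{equation}

\begin{lemma}\label{ret}
There is an absolute constant $M_0\geq 1$ such that for $M\geq M_0$ and $|\g|\leq1$ the family (\ref{G}) satisfies the hypotheses of Lemma \ref{amo} with $\theta=3\g/4$.
\end{lemma}
\begin{proof}
All estimates below are uniform for $|a|\leq11$, $|\g|\leq1$ and $|\im y|\leq2$. The matrix $\Psi(t)=\mathrm{diag}(e^{-g(t)},e^{g(t)})\Phi^t(0,y)$ satisfies $\Psi(0)=I$, $\Psi(1)=\Phi^1(0,y)$ and
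\[
\Psi'(t)=\mat{0}{ce^{-2g(t)}f(y+\g t)}{ce^{2g(t)}}{0}\Psi(t).
\]
The functions $ce^{2g}$ and $ce^{-2g}$ are probability densities on $[0,1]$, so the integral of the norm of the coefficient matrix is bounded independently of $M$. The upper entry is $O(c)$ on $[0,\frac12]$ and the lower entry is $O(c)$ on $[\frac12,1]$. By Gronwall's inequality, deleting them there changes $\Psi(1)$ by $O(c)$. The remaining equation is triangular on each half, and so
\[
\Psi(1)=\mat{1}{\int_{1/2}^1ce^{-2g(t)}f(y+\g t)\,dt}{0}{1}\mat{1}{0}{\int_0^{1/2}ce^{2g(t)}dt}{1}+O(c).
\]
As $M\to\infty$ the two densities concentrate at $t=\frac14$ and $t=\frac34$ respectively. Thus, with $f=f(y+\theta)$,
\[
G^a(y)\longrightarrow P\mat1f01\mat1011P^{-1}=\mat{2+f}{-1}{1}{0}.\qedhere
\]
\end{proof}

\section{Nonuniform hyperbolicity near constants}\label{near}

We will run the flow (\ref{X}) on the two angles provided by Lemma \ref{pair}.

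\begin{lemma}\label{main}
There is a constant $C$, depending only on $d$, with the following property. Let $\a$ be irrational, $h>0$, $k\in\Z^d\setminus\{0\}$ and $\eta=\|k\cdot\a\|_\T$. Suppose that $\eta\leq|k|^{-d}$ and that
\[
\delta=C(1+h)\,\eta^{1-1/d}e^{2\pi h|k|}\leq1.
\]
Then there is a nonuniformly hyperbolic cocycle $A$ over $\a$ with $\|A-I\|_h\leq\delta$.
\end{lemma}
\begin{proof}
After changing the sign of $k$ if necessary we have $\eta=k\cdot\a+p$ with $p\in\Z$. Dividing $(k,p)$ by a common factor decreases $\eta$, $|k|$ and $\delta$, so we may assume that it is primitive. If $C>d+1$ then Lemma \ref{pair} applies and gives $k'$ and $\g$. Set
\[
M=M_0+2\pi h|k'|\leq(M_0+2\pi dh)\eta^{-1/d}.
\]
By Lemmas \ref{amo} and \ref{ret} we can fix $a$ so that $G=G^a$ is nonuniformly hyperbolic over $\g$. Define
\[
A(x)=\Phi^\eta(k\cdot x,k'\cdot x).
\]

Since $k$ and $k'$ are independent, the map $x\mapsto(k\cdot x,k'\cdot x)$ takes $\T^d$ onto $\T^2$ and preserves Haar measure. It sends $\a$ to $(\eta,\g\eta)$, so $A_n(x)=\Phi^{n\eta}(k\cdot x,k'\cdot x)$. For $0\leq s<1$, real $y$ and $t\geq1$, the identity
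\[
\Phi^t(s,y)=\Phi^{t+s}(0,y-\g s)\,\Phi^s(0,y-\g s)^{-1}
\]
gives
\[
\log\|\Phi^t(s,y)\|=\log\|G_{\lfloor t\rfloor}(y-\g s)\|+O(1),
\]
with an error independent of $s$, $y$ and $t$. It follows that $L(\a,A)=\eta L(\g,G)>0$. It also follows that $G$ would be uniformly hyperbolic if $A$ were. Hence $A$ is nonuniformly hyperbolic.

Now let $\max_i|\im x_i|<h$. Along the trajectory that defines $A(x)$ we have $|\im s|\leq h|k|$ and $|\im y|\leq h|k'|$. By (\ref{c}) and the choice of $M$,
\[
|cf(y)|\leq3e^{-M}\big(13+4e^{2\pi h|k'|}\big)\leq51.
\]
Therefore
\[
\eta\|X(s,y)\|\leq\eta\big(2\pi Me^{2\pi h|k|}+51\big)\leq\tfrac12\delta
\]
if $C$ is large enough in terms of $d$. This gives $\|A-I\|_h\leq e^{\delta/2}-1\leq\delta$.
\end{proof}

\subsection*{Proof of Theorem \ref{t1}}
By (\ref{hyp}) there is a $b>2\pi hd/(d-1)$ such that $\|k\cdot\a\|_\T\leq e^{-b|k|}$ for infinitely many $k$. Along these $k$ the number $\delta$ of Lemma \ref{main} tends to zero, and eventually $\eta\leq|k|^{-d}$. This proves the theorem for $A_0=I$.

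Let $R_t$ be rotation by the angle $2\pi t$. Suppose that $A_0=QR_{l\cdot\a}Q^{-1}$ with $Q\in\SL(2,\R)$ and $l\in\Z^d$, and put $B(x)=QR_{l\cdot x}$. Then $B(x+\a)B(x)^{-1}=A_0$, so
\begin{equation}\label{rot}
\|B(\cdot+\a)AB^{-1}-A_0\|_h\leq\|B\|_h^2\,\|A-I\|_h.
\end{equation}
The theorem follows for these $A_0$. They are dense in the set $|\tr A_0|\leq2$, since the numbers $l\cdot\a$ are dense modulo one. \qed

\bigskip
To pass to operators we use the known fact that a small perturbation of a Schr\"odinger cocycle can be conjugated back to Schr\"odinger form (see \cite{AJ}). We include a proof for the case at hand, since we want constants that do not depend on $h$.

\begin{lemma}\label{sch}
Let $E\neq0$. If $A$ is a cocycle for which $\delta=\|A-S_E\|_h$ is small enough, then $A$ is conjugate to some $S_{E-V}$ with $\|V\|_h=O(\delta)$. Both the smallness and the implied constant depend only on $E$.
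\end{lemma}
\begin{proof}
Write $A=(a_{ij})$ and $u^+(x)=u(x+\a)$. We look for a real analytic $u$ such that
\[
B=\mat{u^+a_{11}+a_{21}}{u^+a_{12}+a_{22}}{u}{1}
\]
has determinant one. This means that
\[
Eu^+=(1-a_{21})+(E-a_{11})u^++a_{22}u+a_{12}uu^+.
\]
The map $u\mapsto u^+$ is an invertible isometry for $\|\cdot\|_h$. On the ball $\|u\|_h\leq2\delta/|E|$ the right side has norm at most $\delta+O(\delta^2)$ and Lipschitz constant $O(\delta)$. So the contraction principle gives a solution in this ball, and then $\|B-I\|_h=O(\delta)$.

The second row of $B(x+\a)A(x)$ is the first row of $B(x)$. Hence the second row of $B(x+\a)A(x)B(x)^{-1}$ is $(1,0)$. This matrix has determinant one and is within $O(\delta)$ of $S_E$, so it has the required form.
\end{proof}

\subsection*{Proof of Theorem \ref{t2}}
Choose $l\neq0$ with $E=2\cos(2\pi l\cdot\a)\in I$. Then $E\neq0$, and after changing the sign of $l$ if necessary we have $S_E=QR_{l\cdot\a}Q^{-1}$ with $Q\in\SL(2,\R)$. By Theorem \ref{t1} and Lemma \ref{sch} there is a $V$ with $\|V\|_h<\ep$ for which $S_{E-V}$ is nonuniformly hyperbolic. By (A) the point $E$ is in the spectrum, and by (C) we have $L>0$ on an open interval $J$ with $E\in J\subset I$. For every $x$ the spectral projection onto $J$ is non-zero, while by (B) there is no absolutely continuous spectrum in $J$. \qed

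\subsection*{Proof of Corollary \ref{c1}}
One implication is the theorem of Cai. Suppose that $\a$ is not Diophantine and fix $r\geq1$. There are infinitely many $k$ with $\eta=\|k\cdot\a\|_\T\leq|k|^{-2r-d}$. Apply Lemma \ref{main} with $h=1/|k|$, followed by (\ref{rot}) and Lemma \ref{sch} with a fixed $E$ as in the last proof. Since $h\leq1$ and $d\geq2$, this gives an analytic $V$ with singular spectrum and with $\|V\|_h=O(\eta^{1/2})$, uniformly in $k$. By Cauchy's estimate its $C^r$ norm is $O(|k|^r\eta^{1/2})$, which tends to zero. \qed

\section{Periodic operators}\label{per}

In this section $\a$ need not be irrational. Let $z(V,\a)$ be the Lebesgue measure of $Z(V,\a)$. This set lies in $[-R,R]$ for any $R\geq2+\max|V|$. Our aim is to find rational $\a$ for which $z(V,\a)$ is small.

For a probability measure $\nu$ on $[-R,R]$ put
\[
w_\nu(E)=\int\log|E-t|\,d\nu(t)+\pi i\,\nu\big((E,\infty)\big).
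\]

\begin{lemma}\label{pot}\hfill
\begin{enumerate}[label=(\roman*)]
\item If $\nu_j\to\nu$ weakly then $w_{\nu_j}\to w_\nu$ in $L^1[-R,R]$.
\item If $\nu\neq\nu'$ then $w_\nu(E)\neq w_{\nu'}(E)$ for almost every $E$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The function $w_\nu$ is the integral against $\nu$ of the map $t\mapsto\log(\,\cdot-t+i0)$, and this map is continuous from $[-R,R]$ to $L^1[-R,R]$.

(ii) On the upper half-plane let $F(\zeta)=\int\log(\zeta-t)\,d(\nu-\nu')(t)$. Since $|\im F|\leq\pi$, the holomorphic function $e^{iF}-1$ is bounded. It is not identically zero, because $F'$ is the Stieltjes transform of $\nu-\nu'$. So its boundary values are non-zero almost everywhere. The boundary values of $F$ are $w_\nu-w_{\nu'}$ almost everywhere.
\end{proof}

Let $\mu_n(x)$ be the $(0,0)$ entry of $H_{V,\a,x}^n$. Expanding the power shows that
\begin{equation}\label{mom}
\mu_n(x)=V(x)^n+p_n\big(V(x-n\a),\dots,V(x+n\a)\big),
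\end{equation}
where $p_n$ is a fixed polynomial of degree less than $n$. The density of states is the measure $\nu$ on $[-R,R]$ whose $n^{th}$ moment is $\int\mu_n(x)dx$. The Thouless formula \cite{DF} says that $L=\operatorname{Re}w_\nu$. It holds for every $\a$, as one sees by averaging over the cosets of the closure of $\Z\a$. The next lemma is a version of one due to Avila and Damanik \cite{AD}.

\begin{lemma}\label{usc}
The function $z$ is upper semicontinuous on $C(\T^d)\times\T^d$.
\end{lemma}
\begin{proof}
Let $(V_j,\a_j)\to(V,\a)$. By (\ref{mom}) the densities of states converge weakly, so $L_j\to L$ in $L^1[-R,R]$ by Lemma \ref{pot}. For any $\ep>0$, each point of $Z(V_j,\a_j)$ satisfies either $L\leq\ep$ or $|L_j-L|>\ep$. Hence $\limsup z(V_j,\a_j)$ is at most the measure of $\{E\in[-R,R];\ L(E)\leq\ep\}$. Now let $\ep\to0$.
\end{proof}

Suppose that $\a$ has finite order $q\geq3$ in $\T^d$, so that each $H_{V,\a,x}$ is periodic. We recall some Floquet theory (see \cite{DF}). Let $\Delta(E,x)$ be the trace of the $q^{th}$ iterate of $S_{E-V}$ at $x$. The spectrum of $H_{V,\a,x}$ is the union of closed bands $B_1(x),\dots,B_q(x)$, numbered from left to right. Their endpoints are the roots of $\Delta\pm2$ and depend continuously on $x$. Two bands can meet only at a multiple root. The density of states $\nu_x$ of this single operator has no atoms, gives mass $1/q$ to each band, and has moments
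\begin{equation}\label{momx}
\int t^n\,d\nu_x(t)=\frac1q\sum_{j=1}^q\mu_n(x+j\a).
\end{equation}
The function $\operatorname{Re}w_{\nu_x}(E)$ is non-negative, is continuous in $x$ and vanishes exactly on the bands. Its mean over $x$ is $L(E)$. Thus $E\in Z(V,\a)$ if and only if $E$ lies in a band for every $x$.

Let $D(x)$ be the product of the discriminants in $E$ of $\Delta+2$ and $\Delta-2$. It is a polynomial in the numbers $v_j=V(x+j\a)$ for $1\leq j\leq q$. Now $\Delta$ equals $\prod_j(E-v_j)$ plus terms of lower total degree, so the homogeneous part of $D$ of highest degree is
\begin{equation}\label{top}
\prod_{i<j}(v_i-v_j)^4.
\end{equation}
Say that $(V,\a)$ has {\it open gaps} if $D$ is not identically zero on $\T^d$.

\begin{lemma}\label{band}
Suppose that $V$ is analytic, that $\a$ has order $q$ and that $(V,\a)$ has open gaps. For any $x,x'\in\T^d$, all but finitely many $E\in Z(V,\a)$ satisfy
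\[
|w_{\nu_x}(E)-w_{\nu_{x'}}(E)|\leq\pi/q.
\]
\end{lemma}
\begin{proof}
Join $x$ to $x'$ by two segments that meet at a point where $D\neq0$. By analyticity $D$ has only finitely many zeros on this path. Discard the endpoints of the bands at these zeros. Any other $E\in Z(V,\a)$ lies in exactly one band at each point of the path. The sets where $E\in B_i$ are closed and the path is connected, so the index $i$ is constant. Therefore $w_{\nu_x}(E)$ and $w_{\nu_{x'}}(E)$ both have real part zero and imaginary part between $\pi(q-i)/q$ and $\pi(q-i+1)/q$.
\end{proof}

\begin{lemma}\label{small}
Fix $n\geq1$, a non-zero $m\in\Z^d$ and $c>0$. Let $V_j$ be uniformly bounded analytic potentials and let $\a_j$ have orders $q_j\to\infty$. Suppose that each $(V_j,\a_j)$ has open gaps and satisfies
\[
m\cdot\a_j\in\Z\qquad\text{and}\qquad|\widehat\mu_n(m)|\geq c.
\]
Then $z(V_j,\a_j)\to0$.
\end{lemma}
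\begin{proof}
Since $m\cdot\a_j\in\Z$, the $m^{th}$ Fourier coefficient of the function (\ref{momx}) is $\widehat\mu_n(m)$. As $m\neq0$, there are two points at which the values of this function differ by at least $c$. Let $\nu_j$ and $\nu_j'$ be the densities of states at these points.

Every subsequence has a further subsequence along which $\nu_j\to\nu$ and $\nu_j'\to\nu'$ weakly. The limits are different, since their $n^{th}$ moments are. By Lemma \ref{pot} the functions $w_{\nu_j}-w_{\nu_j'}$ converge in $L^1[-R,R]$ to a function that is non-zero almost everywhere. So the measure of the set where they are at most $\pi/q_j$ in absolute value tends to zero. By Lemma \ref{band} this measure is at least $z(V_j,\a_j)$.
\end{proof}

\section{Absence of absolutely continuous spectrum}\label{abs}

For a non-zero $m\in\Z^d$ let $m^*$ be a primitive vector parallel to $m$ and put
\[
T_m=\{\a\in\T^d;\ m^*\cdot\a\in\Z\}.
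\]
This is a torus of dimension $d-1\geq1$ on which $m\cdot\a\in\Z$.

\begin{lemma}\label{tor}\hfill
\begin{enumerate}[label=(\roman*)]
\item A non-empty open set $U\subset\T^d$ meets $T_m$ for all $m$ outside finitely many lines.
\item If $k\in\Z^d$ is linearly independent of $m$, then every point of $T_m$ is a limit of points $\a_j\in T_m$ of prime orders $q_j\to\infty$ with $k\cdot\a_j\notin\Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Any point can be moved into $T_m$ by changing one coordinate by at most $1/\max_i|m_i^*|$.

(ii) The character $\a\mapsto k\cdot\a$ is non-trivial on $T_m$, so the complement of its kernel is open and dense there. Every non-empty open subset of $T_m$ contains points of order $q$ for all large primes $q$.
\end{proof}

The irrational vectors that satisfy the hypothesis of (D) form a dense $G_\delta$ set. By (B) and (D), it is enough in both theorems to show that $z=0$ on a dense $G_\delta$ set of $\a$.

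\subsection*{Proof of Theorem \ref{t3}}
Fix $N\in\Z^+$ and a finite set $S=-S\subset\Z^d$ whose span has dimension at least two. Let $\mathcal K$ be the compact set of real trigonometric polynomials with $1/N\leq|\widehat V(k)|\leq N$ for $k\in S$ and $\widehat V(k)=0$ otherwise. By Lemma \ref{usc} the set
\[
\mathcal O=\{\a;\ z(V,\a)<1/N\text{ for all }V\in\mathcal K\}
\]
is open. There are countably many pairs $(S,N)$, so by Baire's theorem we need only show that $\mathcal O$ meets a given non-empty open set $U$.

Choose an edge of the convex hull of $S$. Let $k_0$ be one of its endpoints and let $k_1$ be the next point of $S$ along it. The origin is in the relative interior of the hull and the edge is a proper face. Hence there is a linear form $\varphi$ that is at most $1$ on the hull and equals $1$ exactly on the edge. In particular $k_0$ and $k_1$ are linearly independent. The vectors
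\[
m=(n-1)k_0+k_1,\qquad n\geq2,
\]
lie on distinct lines, none of which contains $k_0$. By Lemma \ref{tor} we can fix $n$ and find $\a_j\in U\cap T_m$ of prime orders $q_j\to\infty$ with $k_0\cdot\a_j\notin\Z$.

Since $\varphi(m)=n$, the vector $m$ is not a sum of fewer than $n$ elements of $S$. If it is a sum of $n$ elements then they all lie on the edge, and by the choice of $k_1$ one of them is $k_1$ and the others are $k_0$. So (\ref{mom}) gives, for every $\a$ and every $V\in\mathcal K$,
\[
|\widehat\mu_n(m)|=n\,|\widehat V(k_0)|^{n-1}|\widehat V(k_1)|\geq N^{-n}.
\]

Next we check that $(V,\a_j)$ has open gaps. Choose $y\in\R^d$ so that $k\cdot y$ attains its maximum on $S$ only at $k_0$. Then $k_0\cdot y>0$, and as $t\to\infty$
\[
V(-ity+l\a_j)=e^{2\pi tk_0\cdot y}\big(\widehat V(k_0)e^{2\pi il\,k_0\cdot\a_j}+o(1)\big).
\]
The leading coefficients are distinct for $1\leq l\leq q_j$, because $q_j$ is prime and $k_0\cdot\a_j\notin\Z$. By (\ref{top}) we get $D(-ity)\neq0$ for large $t$. Since $D$ is entire, it cannot vanish identically on $\T^d$.

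Lemma \ref{small} now shows that $z(V_j,\a_j)\to0$ for every sequence $V_j\in\mathcal K$. Hence $\a_j\in\mathcal O$ for large $j$. \qed

\subsection*{Proof of Theorem \ref{t4}}
We first show that the set
\[
\mathcal M=\{m\neq0;\ \widehat{V^n}(m)\neq0\text{ for some }n\geq1\}
\]
is not contained in a finite union of lines $\ell_1,\dots,\ell_r$ through the origin. Suppose that it is. Since $V$ has rank at least two, for each $i$ there is a derivative $\partial_i$, in a direction orthogonal to $\ell_i$, with $\partial_iV\not\equiv0$. The operator $\partial_1\cdots\partial_r$ kills every $V^n$, hence also $e^{tV}$. But $e^{-tV}\partial_1\cdots\partial_re^{tV}$ is a polynomial in $t$ in which the coefficient of $t^r$ is $\prod_i\partial_iV$. By analyticity this product is not identically zero, a contradiction.

Now we describe the exceptional couplings. Whenever $\widehat{V^n}(m)\neq0$ and $\a$ has finite order, the coefficient $\widehat\mu_n(m)$ attached to $(\l V,\a)$ is a non-zero polynomial in $\l$, by (\ref{mom}). We discard its roots. Next let $\a$ have odd prime order $q$ and suppose that $k\cdot\a\notin\Z$ for some $k$ with $\widehat V(k)\neq0$. The $q$ functions $V(\cdot+j\a)$ are then distinct, so by analyticity they take distinct values at some point $x$. By (\ref{top}) the number $D(x)$ attached to $(\l V,\a)$ is a non-zero polynomial in $\l$, and we discard its roots too. Only countably many values have been removed.

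Fix any other $\l$ and a non-empty open set $U$. By Lemma \ref{tor} (i) there are $n$ and $m\neq0$ with $\widehat{V^n}(m)\neq0$ and a point $\a_*\in U\cap T_m$ of finite order. Choose $k$ independent of $m$ with $\widehat V(k)\neq0$, and let $\a_j\to\a_*$ be given by Lemma \ref{tor} (ii). For large $j$ the pairs $(\l V,\a_j)$ have open gaps. Their coefficients $\widehat\mu_n(m)$ converge to that of $(\l V,\a_*)$, which is not zero. Thus $z(\l V,\a_j)\to0$ by Lemma \ref{small}.

It follows that each set $\{\a;\ z(\l V,\a)<1/N\}$ is dense, and it is open by Lemma \ref{usc}. The intersection of these sets is the required dense $G_\delta$. \qed

\end{document}
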